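# Barrier Monte Carlo and the Optimal Cost of Log-concave Posterior Sampling

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper determines, up to logarithmic factors, how many single-observation likelihood evaluations are needed to simulate from a log-concave posterior when the data are tall. Given $n$ log-concave terms in $d$ dimensions, a draw with total variation error $\varepsilon$ is obtained from a cold start using $\tilde O(nd+\mathrm{poly}(d))$ evaluations. Accuracy and conditioning enter only through logarithms. No smoothness, posterior contraction or bound on individual terms is assumed, and hard constraints are allowed. The marginal likelihood can be estimated to any fixed relative accuracy at the same cost. Conversely, $nd/2$ evaluations are needed even for the normal location model. Algorithms which only evaluate the full likelihood need nearly $nd^2$, so sub-sampling provably gains a factor of $d$ over this class. The method uses a uniform sub-sample to define the geometry of a Gibbs sampler, and random probes to find the observations which matter at each step.

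**Keywords:** Control variates; Log-concave sampling; Marginal likelihood; Markov chain Monte Carlo; Sub-sampling; Universal barrier.

## 1. Introduction

When a data set is large, most of the effort of Bayesian computation goes into evaluating the likelihood. Standard Markov chain Monte Carlo (MCMC) visits all $n$ observations at every iteration, and the number of iterations grows with the dimension $d$ of the parameter. Much work has sought to avoid paying the product of these two costs without changing the distribution being sampled. Three families of methods have emerged; see Bardenet et al. (2017) for a review.

Divide-and-conquer methods analyse parts of the data separately and then merge the results (Scott et al., 2016). The merging step is usually approximate. It can be made exact (Dai et al., 2019), but this is expensive when the parts are numerous or disagree.

Approximate sub-sampling methods replace the gradient or the acceptance ratio by an estimate computed from a few observations (Welling and Teh, 2011). They are simple to run, but reducing their bias to $\varepsilon$ typically costs a power of $1/\varepsilon$.

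Exact sub-sampling methods remove this bias. The ScaLE algorithm of Pollock et al. (2020) combines control variates, local bounds and Poisson thinning. In regular problems its cost per effective draw does not grow with $n$, following an initialisation which is linear in $n$. Related results hold for piecewise deterministic and Metropolis-type samplers (Bierkens et al., 2019; Cornish et al., 2019), and Lee et al. (2021) give non-asymptotic bounds for well-conditioned sums. These guarantees rest on regularity, such as bounded derivatives of the individual terms together with concentration of the posterior. Johndrow et al. (2020) give examples in which the benefit disappears. It is therefore natural to ask whether sub-sampling helps only because regular posteriors are simple.

Log-concavity gives a broad setting in which to ask this question. Here the available general-purpose algorithms evaluate the full likelihood. They use $\tilde O(d^3)$ such evaluations to standardise the target (Liu et al., 2026) and $\tilde O(d^{5/2})$ to produce a first draw (Kook and Vempala, 2026), where $\tilde O$ hides logarithmic factors. No algorithm of this kind can manage with substantially fewer than $d^2$ (Vempala, 2026). Each of these figures must be multiplied by $n$.

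This paper shows that, for tall data, $\tilde O(nd)$ evaluations of individual terms suffice for **every** log-concave posterior, and that this is optimal. Up to logarithms, a posterior draw costs as much as one finite-difference gradient of the log-likelihood, initialisation included. The same holds for the marginal likelihood. The sampler is exact in the sense in which a geometrically ergodic MCMC algorithm is: error $\varepsilon$ costs only a power of $\log(1/\varepsilon)$.

The new idea is to use a uniform sub-sample to choose the *geometry* of the sampler. The sub-sample defines a convex body, and the barrier function of that body determines how far the chain moves in one step. The chain then slows down automatically wherever many observations are about to become important. The few which remain important are identified by evaluating the likelihood at a small number of random points.

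Several ingredients come from earlier work. The Gibbs sampler is that of Gopi et al. (2023), whose spectral gap was established by Gu, Shi and Tian (2026); Gu, Shi, Tian and Yang (2026) apply it to polytopes. The barrier is the universal barrier of Nesterov and Nemirovskii (1994). Annealing the weight of a barrier follows Lee and Vempala (2018) and Kook and Vempala (2024). That a point satisfying a random sample of constraints violates few others is the principle behind Clarkson (1995). The use of control variates, local bounds and Poisson estimators follows Pollock et al. (2020).

Section 2 states the main results. Section 3 describes an idealised sampler and Section 4 shows how to implement it by sub-sampling. Section 5 collects the costs, and Section 6 gives examples. The longer proofs are in the appendices.

## 2. The Cost of a Log-concave Posterior

The target is
$$
\pi(x)=Z^{-1}e^{-f(x)},\qquad f=\sum_{i=1}^n f_i,\qquad x\in\mathbb R^d,
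$$
with the prior counted as one of the terms. An *evaluation* returns $f_i(x)$ for one chosen pair $(i,x)$. A *pass* evaluates all $n$ terms at one point. Arithmetic is exact, and cost is the number of evaluations. Write $B(x,r)$ for a closed Euclidean ball.

**Condition 1.** *Each $f_i:\mathbb R^d\to(-\infty,\infty]$ is convex and lower semicontinuous. There are known $x_0$, $0<r\le R$ and $M\ge1$ such that $f=\infty$ outside $B(x_0,R)$ and $f\le\inf f+M<\infty$ on $B(x_0,r)$.*

Throughout, $c$ and $C$ are positive universal constants which may change from line to line. For $\varepsilon\in(0,1/2)$ and a sufficiently large universal constant $C_0$, put
$$
L=\Big\lceil C_0\log\frac{2ndMR}{r\varepsilon}\Big\rceil .
$$

**Theorem 1.** *Suppose that Condition 1 holds.*

*(a) There is an algorithm which makes at most*
$$
nd\,L^C+(dL)^C \tag{1}
$$
*evaluations and returns a point whose law is within $\varepsilon$ of $\pi$ in total variation.*

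*(b) There is an algorithm which makes at most $\varepsilon^{-2}$ times as many evaluations and returns $\hat Z$ such that $|\log\hat Z-\log Z|\le\varepsilon$ with probability at least $3/4$.*

*Proof.* See Section 5 for (a) and Appendix E for (b). ∎

**Theorem 2.** *For all $n$ and $d$ there is a family of normal location posteriors, satisfying Condition 1 with $r=R$ and $M\le Cnd$, with the following property. No algorithm making at most $nd/2$ evaluations achieves, on every member of the family, either total variation error $1/2$ or $|\log\hat Z-\log Z|\le1/2$ with probability $3/4$.*

*Proof.* See Appendix F. ∎

The two bounds agree up to logarithms once $n\ge d^C$. The second part of Condition 1 is mild, because $M$ and $R/r$ appear only in $L$. Log-concave distributions have exponential tails, so a posterior with unbounded support can first be truncated to a large ball.

A quantity will be called *negligible* if it is at most $Ce^{-cL^2}$. It remains negligible when multiplied by a fixed polynomial in $n$, $d$, $L$ and $1/\varepsilon$, and the choice of $C_0$ makes the total of all negligible errors smaller than $\varepsilon/10$. Any subroutine which exceeds its stated budget is stopped; this will always have negligible probability.

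## 3. Barrier Monte Carlo

Fix
$$
a=dL^2,\qquad \rho=a^4,\qquad k=L^{10},\qquad \Omega_u=\{x:f(x)\le\inf f+u\}.
$$
Affine coordinates are called *adapted* to $f$ if
$$
B(0,1)\subset\Omega_a\subset B(0,\rho). \tag{2}
$$
This is a very crude form of preconditioning. It is assumed for now, and Section 4.3 shows how to obtain it.

### 3.1. Control variates and a sub-sampled body

Let $e_1,\dots,e_d$ be the coordinate vectors. Using $2d+1$ passes, compute $c_{ij}=f_i(e_j)+f_i(-e_j)-2f_i(0)$ and the affine functions
$$
\ell_i(x)=f_i(0)+\frac12\sum_{j=1}^d\big[x_j\{f_i(e_j)-f_i(-e_j)\}-\rho\,c_{ij}\big].
$$
Put $D_i=f_i-\ell_i$ and $\ell=\sum_i\ell_i$. The $j$th coordinate of any subgradient of $f_i$ at $0$ lies within $c_{ij}/2$ of $\{f_i(e_j)-f_i(-e_j)\}/2$. Also, (2) gives $\sum_ic_{ij}\le2a$ and $|f(e_j)-f(-e_j)|\le a$. Hence
$$
D_i\ge0\ \text{ on }B(0,\rho),\qquad \sum_iD_i\le3\rho da\le a^6\ \text{ on }\Omega_a. \tag{3}
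$$

Form a sub-sample $S$ by keeping each index independently with probability $n^{-1/3}$, and define
$$
P=\Big\{x\in B(0,\rho):\sum_{i\in S}D_i(x)\le a^6\Big\},\qquad P'=(1-1/a)P .
$$
By (3), $P$ is a convex body containing $\Omega_a$. Testing membership of $P$ costs $|S|$ evaluations. Let $\mathcal G$ be the grid $a^{-5}\mathbb Z^d$.

**Lemma 1.** *Except with negligible probability, $|S|\le2n^{2/3}+L^2$ and*
$$
\sum_{i=1}^n\min\{D_i(z),1\}\le4a^6n^{1/3}\quad\text{for every }z\in\mathcal G\cap P. \tag{4}
$$

*Proof.* The first claim is Bernstein's inequality. Suppose that the inequality in (4) fails at a fixed $z\in\mathcal G\cap B(0,\rho)$. Then $\sum_{i\in S}\min\{D_i(z),1\}$ has mean at least $4a^6$, so Chernoff's bound gives $\mathbb P(z\in P)\le e^{-a^6/2}$. There are at most $(3a^9)^d\le e^a$ grid points in the ball. ∎

### 3.2. A Gibbs sampler driven by the barrier

Let $h_P(\xi)=\max_{y\in P}\langle\xi,y\rangle$, and let $q_0$ be the probability density proportional to $e^{-h_P}$. For $x$ in the interior of $P$ define
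$$
\psi(x)=\log\int e^{\langle\xi,x\rangle}q_0(\xi)\,d\xi,\qquad q_x(\xi)=e^{\langle\xi,x\rangle-\psi(x)}q_0(\xi).
$$
The function $\psi$ is the universal barrier of $P$, normalised so that $\psi(0)=0$. The density $q_x$ has mean $\nabla\psi(x)$ and covariance $H(x)=\nabla^2\psi(x)$.

Write $|u|_x^2=u^\top H(x)u$, and let $\mathsf d$ be the corresponding Riemannian distance on $\operatorname{int}P$. Write $\|u\|_{P-x}=\inf\{v>0:x+u/v\in P\}$. Finally, $\omega$ denotes a standard Gaussian vector.

**Lemma 2.** *For $x\in P'$ the following hold.*

1. *$\sup_{P'}\psi-\inf_{P'}\psi\le a/16$.*
2. *If $\xi\sim q_x$, then $\mathbb E|\xi|^2\le2d^2a^2$ and $\mathbb P(|\xi|>4a^2)$ is negligible. Moreover $(e\rho)^{-2}I\preceq H(x)\preceq2d^2a^2I$.*
3. *$\|u\|_{P-x}\le\frac e2|u|_x$ for all $u$, and $\mathbb E\|H(x)^{-1/2}\omega\|_{P-x}\le C\log^2(1+d)$.*
4. *$|y-x|_x\le e^{\mathsf d(x,y)}-1$ for all $y\in\operatorname{int}P$.*

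*Proof.* See Appendix A. ∎

Part 3 is the essential one. A Gaussian perturbation with covariance $H(x)^{-1}$ has length about $\sqrt d$ in the local norm, yet it stays in $P$ after shrinking by only a logarithmic factor.

For $0\le\lambda\le e^L$ and $0\le\alpha\le1$, consider the intermediate targets
$$
\nu_{\lambda,\alpha}(x)=Z(\lambda,\alpha)^{-1}\exp\{-f(x)-\lambda|x|-\alpha\psi(x)\}\,\mathbf 1_{P'}(x).
$$
One step of the Gibbs sampler for $\nu=\nu_{\lambda,\alpha}$ starts from $x$, draws $\xi$ as a sum of $k$ independent variables with law $q_x$, and then draws the new state from
$$
\mu_\xi(y)\propto\nu(y)\exp\{\langle\xi,y\rangle-k\psi(y)\}. \tag{5}
$$
Denote its kernel by $\mathsf K$. The next result is essentially due to Gu, Shi and Tian (2026). The short proof is included for completeness.

**Proposition 1.** *Let $x\sim\nu$, and let $\xi\mid x$ follow a regular exponential family with natural parameter $x$ and covariance $F(x)$. If $\operatorname{Var}_\nu\phi\le\vartheta\,\mathbb E_\nu[\nabla\phi^\top F^{-1}\nabla\phi]$ for all smooth $\phi$, then the two-block Gibbs sampler is a positive self-adjoint operator with spectral gap at least $1/(1+\vartheta)$.*

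*Proof.* For bounded $g$ put $\phi(x)=(Ag)(x)=\mathbb E[g(\xi)\mid x]$. Then $\nabla\phi=\operatorname{Cov}(g,\xi\mid x)$, so $\nabla\phi^\top F^{-1}\nabla\phi\le\operatorname{Var}(g\mid x)$ by Cauchy–Schwarz. It follows that $\operatorname{Var}\phi\le\vartheta(\operatorname{Var}g-\operatorname{Var}\phi)$. Thus $\|A\|^2\le\vartheta/(1+\vartheta)$ on centred functions, and the Gibbs kernel is $AA^*$. ∎

In the present case $F=kH$. For $\alpha\ge1/a$ the Brascamp–Lieb inequality, (F2) in Appendix A, gives $\vartheta=k/\alpha$. For $\alpha<1/a$, Lemma 2(1) shows that $\log(\nu_{\lambda,\alpha}/\nu_{\lambda,1/a})$ oscillates by at most $1/16$, which changes the constant by a factor of at most $e^{1/16}$. In all cases one may take
$$
\vartheta(\alpha)=2k\min\{1/\alpha,a\}. \tag{6}
$$

### 3.3. Simulating from the posterior

The sampler follows a path made of $O(L)$ *legs*. Starting from $(\lambda,\alpha)=(e^L,1)$, each leg halves $\lambda$ until $\lambda\le1/\rho$. One further leg takes $\lambda$ to $0$, and the last leg takes $\alpha$ to $0$.

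Each leg is divided into $aK$ equal increments, where $K=1$ except in Appendix E. At each of the resulting targets the Gibbs sampler is run for $\lceil L^2\{1+\vartheta(\alpha)\}\rceil$ steps. The initial law has density proportional to $\exp\{-(e^L+4a)|x|\}$ on $B(0,1/2)$.

**Lemma 3.** *The initial law is at most $2\nu_{e^L,1}$. If $\nu$ is one of the targets and $\nu'$ lies on the path between $\nu$ and the next target, then $\nu\le e^3\nu'$. Moreover,*
$$
\lambda\,\mathbb E_{\nu_{\lambda,1}}|X|\le3a,\qquad Z(e^L,1)=\{1+O(ade^{-L})\}\,e^{-f(0)}\int e^{-e^L|x|}\,dx. \tag{7}
$$

*Proof.* Put $U=f+\psi$ on $P'$. By (2) and Lemma 2(1), $U\le\inf U+2a$ on $B(0,1/2)$. Convexity then gives $U(x)\ge U(0)-4a|x|$ on $P'$ and $U(x)\le U(0)+4a|x|$ on $B(0,1/2)$. Since $\int e^{-\lambda|x|}dx$ is proportional to $\lambda^{-d}$, these bounds give the first claim and the second part of (7).

For $0<v<1$ we have $U((1-v)y)\le U(y)+2av$. Substituting $x=(1-v)y$ therefore gives
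$$
Z((1-v)\lambda,1)\le(1-v)^{-d}e^{2av}Z(\lambda,1).
$$
Letting $v\to0$ proves the first part of (7). On a halving leg $v\le1/a$, and $\nu/\nu'$ is bounded by the ratio of normalising constants, which is at most $e^3$. On the last two legs $\log(\nu/\nu')$ oscillates by at most $1$. ∎

By Proposition 1 and Lemma 3, the law of the chain at the end of each stage is within negligible distance of that stage's target. Since $\sum_{j=0}^{aK}\min\{aK/j,a\}\le CaK\log a$, the entire path takes
$$
\text{at most }KdL^C\text{ Gibbs steps.} \tag{8}
$$

It remains to pass from $P'$ to $P$. Given $X\sim\nu_{0,0}$, put $Y=X/(1-1/a)$ and accept it with probability
$$
\exp\{f(X)-f(Y)-1\}. \tag{9}
$$
This is at most one, because $f(X)\le(1-1/a)f(Y)+f(0)/a\le f(Y)+1$. A change of variables shows that an accepted point has law $\pi(\cdot\mid P)$, and that the probability of acceptance is
$$
e^{-1}(1-1/a)^d\,\frac{\int_Pe^{-f}}{Z(0,0)}\ \ge\ e^{-2}. \tag{10}
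$$
Finally, $\pi(P^c)\le\pi(\Omega_a^c)$ is negligible by (F5).

## 4. Sub-sampling

Applying a general-purpose sampler to (5) would cost polynomially many passes per step. This section reduces that cost to $2L^2$ passes.

### 4.1. Local bounds from random probes

Let $x\in P'$ be the current state, and put $\sigma=L^{-3}$ and $t=\sigma/20$. By Lemma 2(2) and Hoeffding's inequality, $(dL)^C$ draws from $q_x$ give a matrix $\hat H$ with $H(x)/2\preceq\hat H\preceq2H(x)$, except with negligible probability.

For $j=1,\dots,L^2$, let the *probe* $z_j$ be the point of $\mathcal G$ nearest to $x+\sigma\hat H^{-1/2}\omega_j$, where the $\omega_j$ are independent. Using $L^2$ passes, compute
$$
m_i=\max_jD_i(z_j),\qquad \Lambda=\sum_{i=1}^n\min\{m_i,1\}. \tag{11}
$$
Write $D_i^{(u)}(x)=\sup\{D_i(y):\mathsf d(x,y)<u\}$. The next lemma says that the $m_i$ are valid local bounds and that most of them are small.

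**Lemma 4.** *Suppose that (4) holds. Except with negligible probability, all probes lie in $P$,*
$$
\Lambda\le4L^2a^6n^{1/3},\qquad\text{and}\qquad m_i\ge D_i^{(3t)}(x)\ \text{ for every }i .
$$

*Proof.* By Lemma 2(2), rounding to $\mathcal G$ moves a point by at most $\sigma/4$ in the norm $|\cdot|_x$. By Lemma 2(3) and Jensen's inequality, $\|\hat H^{-1/2}\omega\|_{P-x}$ has mean at most $CL^2$ and is a $2$-Lipschitz function of $\omega$. Gaussian concentration gives $\|z_j-x\|_{P-x}\le C\sigma L^2<1$ for all $j$, except with negligible probability. The bound on $\Lambda$ then follows from (4).

Now fix $i$ and $\tau<D_i^{(3t)}(x)$. By Lemma 2(4) there is a point $y$ with $D_i(y)>\tau$ and $|y-x|_x\le\sigma/4$. The set $\{D_i\le\tau\}$ is closed and convex, so $D_i>\tau$ on some half-space $\{z:\langle g,z-y\rangle\ge0\}$. Normalise $g$ so that $g^\top H(x)^{-1}g=1$.

The probe $z_j$ lies in this half-space whenever $\langle g,\hat H^{-1/2}\omega_j\rangle\ge1/2$. The left side is a centred normal variable with variance at least $1/2$, so this event has probability greater than $1/5$. Hence $\mathbb P(m_i\le\tau)\le(4/5)^{L^2}$. Let $\tau$ increase to $D_i^{(3t)}(x)$ and sum over $i$. ∎

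### 4.2. Constructing a replacement potential

The local bounds are used as importance weights, much as in the construction of coresets (Huggins et al., 2016). Put
$$
\gamma=L^4(1+\Lambda),\qquad p_i=\min\{1,\gamma m_i+1/n\}.
$$
Form a set $\mathcal I$ by including each $i$ independently with probability $p_i$, and define the convex function
$$
\hat f=\ell+\sum_{i\in\mathcal I}D_i/p_i. \tag{12}
$$
Since $\sum_ip_i\le\gamma\Lambda+1$, Lemma 4 gives $|\mathcal I|\le n^{2/3}(dL)^C$ except with negligible probability. Let $\hat\mu_\xi$ be the distribution (5) with $f$ replaced by $\hat f$.

> **Algorithm 1. A sub-sampled Gibbs step from $x$.**
>
> 1. Draw $\xi$ as a sum of $k$ independent variables with law $q_x$.
> 2. Draw the probes, compute (11), and construct $\hat f$ as in (12).
> 3. Draw $y\sim\hat\mu_\xi$ and compute $f(y)$ in one pass.
> 4. With probability $\min\{1,e^{\hat f(y)-f(y)-1}\}$ return $y$. Otherwise go to Step 3, making at most $L^2$ attempts.

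**Theorem 3.** *Suppose that (2) and the conclusions of Lemma 1 hold, and let $\nu=\nu_{\lambda,\alpha}$. Algorithm 1 uses at most $2L^2$ passes and $n^{2/3}(dL)^C$ further evaluations. If $\hat{\mathsf K}$ is its kernel, then*
$$
\int\|\hat{\mathsf K}(x,\cdot)-\mathsf K(x,\cdot)\|_{\mathrm{TV}}\;\nu(dx)
$$
*is negligible.*

*Proof.* See Appendix B. ∎

At every step in Section 3.3, the law of the ideal chain is within negligible distance of a law bounded by $e^3\nu$, where $\nu$ is the current target. Theorem 3 therefore allows the implemented and ideal chains to be coupled along the whole path, with negligible probability of disagreement.

### 4.3. Implementation details

The barrier $\psi$ is an intractable integral, but unbiased estimates of its gradient are enough for Algorithm 1.

**Proposition 2.** *Up to negligible total variation error, each of the following can be generated with $(dL)^C$ membership tests for $P$ and $(dL)^C$ computations of $\hat f$:*

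1. *a draw from $q_x$, for any $x\in P'$;*
2. *a draw from $\hat\mu_\xi$, for any $|\xi|\le4ka^2$.*

*Proof.* See Appendix C. ∎

Adapted coordinates are found by the sampler itself, through the following self-improvement property.

**Proposition 3.** *Given coordinates adapted to $f$, one can find, except with negligible probability, coordinates in which*
$$
B(0,1)\subset\Omega_{a/4},\qquad\Omega_a\subset B(0,\rho/3). \tag{13}
$$
*This takes $2d+1$ passes and $dL^C$ calls to Algorithm 1.*

*Proof.* See Appendix D. ∎

Apply this to a sequence of potentials, each equal to $\beta f$ on $B(x_0,r')$ and to $\infty$ elsewhere. The restriction to the ball is treated as one extra term. Begin with $\beta=2^{-\lceil\log_2M\rceil}$ and $r'=r$, for which rescaling $B(x_0,r)$ gives adapted coordinates. First double $r'$ repeatedly until $r'\ge R$, and then double $\beta$ repeatedly until $\beta=1$.

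Coordinates satisfying (13) for one potential $g$ are adapted to the next potential $g'$. When $\beta$ doubles this is immediate. When $r'$ doubles, $\beta M\le1$ gives
$$
\inf g'\le\inf g\le g(x_0)\le\inf g'+1,
$$
which yields the inner inclusion in (2). For the outer inclusion, suppose that $g'(y)\le\inf g'+a$. Then both $x_0$ and $(x_0+y)/2$ lie in $\{g\le\inf g+a\}\subset B(0,\rho/3)$, so $|y|\le\rho$. Thus $O(L)$ applications of Proposition 3 produce coordinates adapted to $f$.

## 5. Complexity

> **Algorithm 2. Barrier Monte Carlo.**
>
> 1. Find adapted coordinates as in Section 4.3.
> 2. Compute the control variates and draw $S$ as in Section 3.1.
> 3. Follow the path of Section 3.3, using Algorithm 1 for each Gibbs step.
> 4. Apply the test (9). On acceptance return $Y$ in the original coordinates. Otherwise go to Step 3, making at most $L^2$ attempts.

*Proof of Theorem 1(a).* By Section 3.3, Theorem 3 and Proposition 3, the output is within negligible distance of $\pi$. By (8) and Section 4.3, the algorithm computes $O(L)$ sets of control variates and calls Algorithm 1 at most $dL^C$ times. Its cost is therefore at most
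$$
ndL^C+n^{2/3}(dL)^C .
$$
The inequality $n^{2/3}b\le n+b^3$ for $b\ge0$ gives (1). ∎

### 5.1. Overall complexity

Table 1 compares this with algorithms which access the data only through the full likelihood. Their upper bounds follow from Liu et al. (2026) and Kook and Vempala (2025), and their lower bounds from Vempala (2026).

**Table 1.** *Worst-case numbers of evaluations for log-concave posteriors at fixed accuracy, including initialisation and omitting logarithms.*

| | One draw | Marginal likelihood |
|---|---|---|
| Full likelihood, general upper bound | $nd^3$ | $nd^3$ |
| Full likelihood, lower bound | $nd^2$ | $nd^2$ |
| Barrier Monte Carlo (Theorem 1) | $nd+d^C$ | $nd+d^C$ |
| Any algorithm, lower bound (Theorem 2) | $nd$ | $nd$ |

A Laplace approximation computed by finite differences uses of order $nd^2$ evaluations for the Hessian alone. Algorithm 2 avoids a comparable cost because it only needs the shape of the posterior to within the polynomial factor in (2).

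## 6. Examples

### 6.1. Non-smooth and poorly identified regression

Consider quantile, hinge-loss or logistic regression with an arbitrary design and a standard normal prior. The negative log-likelihood terms are convex and Lipschitz. After truncation, $M$ and $R/r$ can be taken polynomial in $n$, $d$, $\log(1/\varepsilon)$ and the largest magnitude in the data. Theorem 1 then applies to every data set, whether or not it shows separation, class imbalance, high leverage or misspecification.

### 6.2. Hard constraints and volumes

Let $A_1,\dots,A_n$ be closed convex sets with $B(x_0,r)\subset\bigcap_iA_i\subset B(x_0,R)$. Take $f_i=0$ on $A_i$ and $f_i=\infty$ elsewhere, as in regression with uniform errors and a uniform prior. An evaluation is now a membership test for a single set, and Condition 1 holds with $M=1$. The intersection can be sampled almost uniformly with $\tilde O(nd+d^C)$ tests, and its volume can be estimated to relative error $\varepsilon$ with $\tilde O(\varepsilon^{-2}(nd+d^C))$ tests.

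## 7. Conclusions

Measured in likelihood evaluations, and up to logarithms, no log-concave posterior for tall data is harder to sample than that of a normal mean. Sub-sampling therefore gives a provable gain without any of the regularity usually invoked to justify it.

The result has three limitations. First, the exponents $C$ are large and have not been optimised, so Algorithm 2 is not proposed as a practical method. Secondly, (1) is the cost of each independent draw. It does not replace the much smaller cost per additional draw which ScaLE attains in regular models. Thirdly, Theorem 2 concerns function values. The optimal cost when gradients of individual terms are also available is not determined here.

## Appendix A. Standard Facts and Proof of Lemma 2

The following known results are used.

**(F1) Polynomial-time sampling** (Lovász and Vempala, 2006, 2007). A density $e^{-W}$ satisfying Condition 1 with $n=1$ and parameters $(r',R',M')$ can be sampled to total variation error $\delta$ with a number of evaluations polynomial in $d$ and $\log\{M'R'/(r'\delta)\}$. For the uniform distribution on a convex body, a weak membership oracle suffices. Given known inner and outer balls, such an oracle for the polar body can be simulated in polynomial time from a membership oracle for the body (Grötschel et al., 1988, Chapter 4).

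**(F2) Brascamp and Lieb (1976).** If $\mu\propto e^{-W-\kappa\psi}$ on $P'$, with $W$ convex and possibly infinite, then $\operatorname{Var}_\mu\phi\le\kappa^{-1}\mathbb E_\mu[\nabla\phi^\top H^{-1}\nabla\phi]$ for Lipschitz $\phi$. Consequently (Gromov and Milman, 1983), $\mu\{\mathsf d(\cdot,A)\ge u\}\le Ce^{-cu\sqrt\kappa}$ whenever $\mu(A)\ge1/2$.

**(F3) Milman (2015, Theorem 1.2 with $p=d$).** If $\zeta$ is log-concave in $\mathbb R^d$ with mean zero and identity covariance, then the average of $(\mathbb E|\langle\zeta,\theta\rangle|^d)^{1/d}$ over unit vectors $\theta$ is at most $C\sqrt d\log^2(1+d)$.

**(F4) Self-concordance** (Bubeck and Eldan, 2019; Gopi et al., 2023). The log-Laplace transform $\psi$ of a log-concave density satisfies $|\nabla^3\psi(x)[u,v,v]|\le2|u|_x|v|_x^2$.

**(F5) Elementary bounds.** A real log-concave variable $V$ with mean zero and unit variance has density at most $1$, and satisfies $\mathbb P(V\ge0)\ge1/e$ and $\mathbb P(V\ge u)\le e^{1-u}$ (Lovász and Vempala, 2007). Next, let $X$ have density proportional to $e^{-U}$ with $U$ convex. Contracting by one half towards a minimiser gives $\mathbb Ee^{(U(X)-\inf U)/2}\le2^d$, and so
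$$
\mathbb P\{U(X)>\inf U+u\}\le2^de^{-u/2}.
$$
If $U$ is $s^{-2}$-strongly convex, then also $\mathbb P\{|X-\mathbb EX|>s(\sqrt d+u)\}\le e^{-u^2/2}$.

*Proof of Lemma 2.* Put $h(\xi)=h_P(\xi)-\langle\xi,x\rangle$, so that $q_x\propto e^{-h}$. This is the support function of $P-x$. Since $B(0,1/a)\subset P-x\subset B(0,2\rho)$,
$$
|\xi|/a\le h(\xi)\le2\rho|\xi| .
$$
Hence $\psi$ oscillates on $P'$ by at most $d\log(2\rho a)\le a/16$, which is part 1. By homogeneity $h(\xi)$ has the Gamma$(d,1)$ law under $q_x$. This gives all of part 2 except the lower bound on $H$.

For part 3, note that $\|u\|_{P-x}=\sup\{\langle b,u\rangle:h(b)\le1\}$. Fix such a $b$ and $p\ge1$. Because $h$ is subadditive, the density of $\xi+pb$ is at most $e^pq_x$. Therefore
$$
p\langle b,u\rangle=\mathbb E\langle\xi+pb-\mathbb E\xi,u\rangle
\le\big(\mathbb E|\langle\xi+pb-\mathbb E\xi,u\rangle|^p\big)^{1/p}
\le e\big(\mathbb E|\langle\xi-\mathbb E\xi,u\rangle|^p\big)^{1/p}.
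$$
Taking $p=2$ gives $\|u\|_{P-x}\le\frac e2|u|_x$. As $\|u\|_{P-x}\ge|u|/(2\rho)$, the lower bound on $H$ follows. Now take $p=d$ and $u=H(x)^{-1/2}\omega$, and apply (F3) to $\zeta=H(x)^{-1/2}(\xi-\mathbb E\xi)$. This gives
$$
\mathbb E\|u\|_{P-x}\le\frac ed\,\mathbb E|\omega|\cdot C\sqrt d\log^2(1+d)\le C\log^2(1+d).
$$

For part 4, let $y_v$ be a curve from $x$ parametrised by Riemannian arc length. By (F4), $|u|_x\le e^v|u|_{y_v}$ for every $u$. Hence $|y_v-x|_x\le\int_0^ve^{v'}dv'=e^v-1$. ∎

## Appendix B. Proof of Theorem 3

The cost follows from Proposition 2 and the bounds on $|S|$ and $|\mathcal I|$. The draws supplied by Proposition 2 may be treated as exact.

Let $x\sim\nu$. Conditionally on $\xi$, the point $x$ has law $\mu=\mu_\xi$. It is enough to show that, except with negligible probability over $x$, $\xi$, the probes and $\mathcal I$, Steps 3 and 4 return a point whose law is within negligible distance of $\mu$.

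**The local bounds hold on almost all of $\mu$.** Let $\tau_i\in[0,\infty]$ be a median of $D_i^{(2t)}$ under $\mu$. Let $E$ be the set of points at distance less than $t$ from each of the $2n$ sets
$$
\{D_i^{(2t)}\ge\tau_i\},\qquad\{D_i^{(2t)}\le\tau_i\}.
$$
Each of these sets has mass at least $1/2$, and $t\sqrt k=L^2/20$. Thus $\mu(E^c)$ is negligible by (F2). The triangle inequality gives
$$
D_i^{(t)}(y)\le\tau_i\le D_i^{(3t)}(y)\qquad(y\in E,\ 1\le i\le n). \tag{14}
$$
The set $E$ is determined by $\xi$, so $x\in E$ except with negligible probability. Lemma 4 and (14) then give $m_i\ge\tau_i$ for all $i$. Define
$$
G=\{y\in\operatorname{int}P:D_i(y)\le m_i\ \text{for all }i\},\qquad G^\circ=\{y:\mathsf d(y,G^c)\ge t\},
$$
with complements taken in $\operatorname{int}P$. Applying (14) again shows that $E\subset G^\circ$. Hence $1-\mu(G^\circ)$ is negligible.

**The replacement potential is accurate on $G$.** Fix $y\in G$ with $f(y)<\infty$. Only indices with $p_i<1$ contribute to $\hat f(y)-f(y)$. For these indices $m_i<1$ and $0\le D_i(y)/p_i\le1/\gamma$. So $\hat f(y)-f(y)$ is a sum of independent centred variables, each bounded by $1/\gamma$, with total variance at most $\Lambda/\gamma\le L^{-4}$. It follows that
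$$
\mathbb E\exp\big[\pm L^2\{\hat f(y)-f(y)\}\big]\le e .
$$
Put $w=e^{f-\hat f}$. By Fubini's theorem and Markov's inequality, except with negligible probability over $\mathcal I$,
$$
\int_G(1+w)\,\mathbf 1\{|\log w|>1\}\,d\mu\quad\text{is negligible.} \tag{15}
$$

**The proposal does not escape from $G$.** Let $\tilde\mu$ be the multiple of $\hat\mu=\hat\mu_\xi$ which equals $w\mu$ on $\{f<\infty\}$. If $y\in G$ and $D_i(y)=\infty$, then $m_i=\infty$ and $p_i=1$, so $\hat f(y)=\infty$ as well. Thus $\tilde\mu=w\mu$ throughout $G$. By (15) and the bound on $1-\mu(G^\circ)$,
$$
\tilde\mu(G^\circ)\ge1/3,\qquad\tilde\mu(G)\le2.8,\qquad\tilde\mu(G\setminus G^\circ)\text{ is negligible.}
$$
Since $\hat f$ is convex, (F2) applies to $\hat\mu$. Use it with $\chi=\min\{1,\mathsf d(\cdot,G^c)/t\}$, which equals $1$ on $G^\circ$ and $0$ on $G^c$:
$$
\hat\mu(G^\circ)\,\hat\mu(G^c)\le\operatorname{Var}_{\hat\mu}\chi\le\frac{\hat\mu(G\setminus G^\circ)}{kt^2}.
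$$
As $kt^2\ge1$, the mass $\hat\mu(G^c)$ is at most $\tilde\mu(G\setminus G^\circ)/\tilde\mu(G^\circ)$, which is negligible. In particular $\tilde\mu(\mathbb R^d)\le3$.

**The rejection step.** A single attempt returns a point according to the sub-probability measure
$$
\min\{w,e^{-1}\}\,\mu\,/\,\tilde\mu(\mathbb R^d).
$$
By (15), the minimum equals $e^{-1}$ outside a set of negligible $\mu$-measure. An accepted point therefore has a law within negligible distance of $\mu$. Each attempt succeeds with probability at least $1/9$, so the probability that $L^2$ attempts all fail is negligible. ∎

## Appendix C. Proof of Proposition 2

A draw from $q_x$ is the product of a Gamma$(d+1,1)$ variable and an independent uniform point of the polar body of $P-x$. That body lies between the balls $B(0,1/(2\rho))$ and $B(0,a)$, so part 1 follows from (F1).

For part 2, put $\kappa=k+\alpha$ and write $\hat\mu_\xi\propto e^{-W-\kappa\psi}$, where
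$$
W(x)=\hat f(x)+\lambda|x|-\langle\xi,x\rangle\quad\text{on }P',
$$
and $W=\infty$ elsewhere. The function $W$ can be computed exactly. By (3), $p_i\ge1/n$ and $\lambda\le e^L$, it satisfies $W\le\inf W+e^{CL}$ on $B(0,1/2)$. By Lemma 2(2), $\kappa\psi$ is $(e\rho)^{-2}$-strongly convex and $\Gamma$-Lipschitz on $P'$, where $\Gamma=8ka^2$.

Put $s=1/(\Gamma a)$. Starting from $0$, run the Gaussian proximal sampler of Lee et al. (2021), which alternates between
$$
y\sim N(x,s^2I)\qquad\text{and}\qquad x\sim Q_y\,e^{-\kappa\psi}\ \text{(normalised)},
$$
where $Q_y(x)\propto\exp\{-W(x)-|x-y|^2/(2s^2)\}$. By (F2) and Proposition 1, its spectral gap is at least $(1+e^2\rho^2/s^2)^{-1}$. The stationary law of $y$ is a mixture of Gaussians centred in $B(0,\rho)$. By convexity of the $\chi^2$-divergence, the first draw of $y$ has divergence at most $e^{4\rho^2/s^2}$ from it. Hence $(dL)^C$ iterations give negligible error.

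It remains to simulate $x$ given $y$. We may assume $|y|\le2\rho$, and then $Q_y$ can be sampled by (F1). The factor $e^{-\kappa\psi}$ is handled by a Poisson estimator, as in Beskos et al. (2006) and Chen et al. (2026).

Draw a reference point $x''\sim Q_y$. Then repeatedly propose $x'\sim Q_y$, rejecting at once if $|x'-x''|>1/\Gamma$. Otherwise draw $N\sim\text{Poisson}(2)$. For each $j\le N$, independently, draw $u_j$ uniformly on the segment $[x'',x']$ and $\zeta_j\sim q_{u_j}$. Accept $x'$ with probability
$$
\prod_{j=1}^N\frac{1-\kappa\langle\zeta_j,x'-x''\rangle}{2}.
$$
Since $\mathbb E\langle\zeta_j,x'-x''\rangle=\psi(x')-\psi(x'')$, this product has expectation
$$
\exp\{-1-\kappa\psi(x')+\kappa\psi(x'')\}\ge e^{-2}.
$$
Replacing $\zeta_j$ by $0$ whenever $|\zeta_j|>4a^2$ puts every factor in $[0,1]$, and changes the expectation negligibly by Lemma 2(2).

Up to negligible error, an accepted point has the required law conditioned on $B(x'',1/\Gamma)$. To remove the conditioning, let $\bar x$ be the mean of $Q_y$. The required law has density at most $e^{1+\Gamma|x-\bar x|}$ with respect to $Q_y$. By the last bound in (F5), both laws give negligible mass to $\{|x-\bar x|>s(\sqrt d+L)\}$, and $2s(\sqrt d+L)\le1/\Gamma$. So the conditioning has negligible effect, and $L^2$ proposals suffice. ∎

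## Appendix D. Proof of Proposition 3

Construct $P$ and follow the path of Section 3.3 as far as $\nu=\nu_{0,1}$. Run the chain for a further $24ka$ steps, and let $Q$ be the convex hull of the states visited during those steps. Up to negligible error, this is the ideal chain in stationarity. By (6) its spectral gap $g$ is at least $1/(3k)$. Put $U=f+\psi$ on $P'$.

**The hull lies in $\Omega_{a/4}$.** Contracting a minimiser of $f$ by the factor $1-1/a$ shows that $\inf U\le\inf f+1+\sup_{P'}\psi$. By (F5), every visited state has $U\le\inf U+a/8$, except with negligible probability. Lemma 2(1) then gives $f\le\inf f+a/4$ at these states, and hence on $Q$.

For the next two steps, work in coordinates in which $\nu$ has mean zero and identity covariance. The algorithm does not need to know them.

**The set $\Omega_a$ lies in $B(0,Ca)$.** Let $y\in P'$ satisfy $U(y)\le\inf U+2a$. Then $U((x+y)/2)\le U(x)+a$ for every $x$. Since $\nu\{B(0,2\sqrt d)\}\ge1/2$, a change of variables gives
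$$
\nu\{B(y/2,\sqrt d)\}\ge2^{-d-1}e^{-a}.
$$
By (F5) the left side is at most $\exp(1+\sqrt d-|y|/2)$, so $|y|\le Ca$. By Lemma 2(1), these points $y$ include the image of $\Omega_a$ under the contraction which takes $P$ to $P'$. That image is a subset of $\Omega_a$ with at least half its diameter, which proves the claim.

**The hull contains $B(0,1/20)$.** For a unit vector $\theta$, put $A=\{x:\langle\theta,x\rangle<1/10\}$. By (F5), $\nu(A)\le3/4$. If $\phi$ is supported on $A$, then
$$
\langle\phi,\mathsf K\phi\rangle_\nu\le(1-g)\|\phi\|_\nu^2+g(\mathbb E_\nu\phi)^2\le(1-g/4)\|\phi\|_\nu^2 .
$$
So the chain remains in $A$ throughout with probability at most $(1-g/4)^{24ka}\le e^{-2a}$. Take a union bound over a net of the unit sphere with mesh $1/(20Ca)$ and at most $e^a$ points. As $Q\subset B(0,Ca)$, the support function of $Q$ is then at least $1/20$ in every direction, except with negligible probability.

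The last two steps show that $\Omega_a$ is contained in a dilation of $Q$ by a factor $Ca$ about a point of $Q$, and this statement does not depend on the coordinates. The polytope $Q$ is known. Without further evaluations, ellipsoidal rounding (Grötschel et al., 1988) gives coordinates in which $B(0,1)\subset Q\subset B(0,2d^2)$. In these coordinates $\Omega_a\subset B(0,Cad^2)\subset B(0,\rho/3)$, which proves (13). ∎

## Appendix E. Estimation of the Marginal Likelihood

This appendix proves Theorem 1(b) by path sampling (Gelman and Meng, 1998). Carry out Steps 1 and 2 of Algorithm 2. The Jacobian of the change of coordinates is known, and (7) gives $\log Z(e^L,1)$ to within $\varepsilon/10$.

The probability (10) can be estimated to relative error $\varepsilon/10$, with probability at least $0.9$, from $\lceil L/\varepsilon^2\rceil$ independent runs with $K=1$. Since $\pi(P^c)$ is negligible, it remains only to estimate $\log\{Z(0,0)/Z(e^L,1)\}$.

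Follow the path once with $K=\lceil L^2/\varepsilon^2\rceil$. By Theorem 3 it is enough to analyse the ideal chain. Each leg is an exponential family $\nu_v\propto e^{vT}\nu_0$ with $0\le v\le v^*$, where $T$ is $|x|$ or $\psi(x)$. Put $m(v)=\mathbb E_{\nu_v}T$, so that $m'(v)=\operatorname{Var}_{\nu_v}T$. The leg contributes $\int_0^{v^*}m(v)\,dv$ to the required logarithm.

Let $\delta=v^*/(aK)$ be the increment. Then
$$
\delta\{m(v^*)-m(0)\}\le3/K. \tag{16}
$$
This follows from (7) on the halving legs, from $|x|\le\rho$ on the next leg, and from Lemma 2(1) on the last.

Estimate the integral by $\delta\sum_{j<aK}T(X_j)$, where $X_j$ is the state at the end of the stage with target $\nu_{j\delta}$. Since $m$ is increasing, (16) bounds the discretisation error by $3/K$. By Lemma 3, $m'(j\delta)\le e^3m'(v)$ for $j\delta\le v\le(j+1)\delta$. A second use of (16) therefore gives
$$
\delta^2\sum_{j<aK}\operatorname{Var}_{\nu_{j\delta}}T\le3e^3/K .
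$$

Covariances between distinct stages, on the same or different legs, are negligible. Indeed, if $\nu$ is a target and $0\le\phi\le1$, then $\phi\nu$ is bounded by $e^3$ times the next target $\nu'$. The next stage therefore maps $\phi\nu$ to within negligible distance of $(\mathbb E_\nu\phi)\nu'$, and later stages carry this to the corresponding multiples of their own targets. All the functions $\delta T$ are bounded by $e^{CL}$, so the resulting errors remain negligible.

On the last leg, $\psi(X_j)$ is replaced by an unbiased estimate. If $u$ is uniform on $[0,1]$ and $\zeta\sim q_{ux}$, then $\mathbb E\langle\zeta,x\rangle=\psi(x)$. By Lemma 2(2), an average of $(dL)^C$ independent copies has variance at most one. This adds at most $1/K$ to the total variance.

Summing over the $O(L)$ legs, both the bias and the variance are $O(L/K)=O(\varepsilon^2/L)$. By Chebyshev's inequality the error is at most $\varepsilon/2$ with probability at least $0.9$. The cost follows from (8) and Theorem 3, as in Section 5. ∎

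## Appendix F. Proof of Theorem 2

Put $R=10^4\sqrt d$, and let
$$
f_i(x)=|x|^2/2-\langle y_i,x\rangle\quad\text{on }B(0,R),
$$
with $f_i=\infty$ elsewhere. The posterior is $N(\bar y,I/n)$ restricted to the ball, where $\bar y$ is the mean of the $y_i$. The family consists of the data sets with $|\bar y|\le R/2$. Each satisfies Condition 1 with $r=R$ and $M=2nR^2$, and Markov's inequality gives
$$
\pi\{x:|x-\bar y|^2\le b\}\ge0.99,\qquad b=100d/n. \tag{17}
$$

Draw the $y_i$ independently from $N(0,200^2I)$. The data then belong to the family with probability at least $0.99$. An evaluation reveals at most one linear functional of one $y_i$. Condition on the algorithm's randomness and on the answers to its evaluations. The $y_i$ remain independent and Gaussian, and their covariances are $200^2$ times orthogonal projections whose ranks sum to at least $nd/2$. Hence $\bar y$ is conditionally Gaussian, with covariance $\Xi$ satisfying
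$$
\operatorname{tr}\Xi\ge200^2d/(2n)=200\,b .
$$

The output $X$ is fixed under this conditioning, so
$$
\mathbb P(|X-\bar y|^2\le b)\le e^{1/2}\,\mathbb Ee^{-|X-\bar y|^2/(2b)}\le e^{1/2}\det(I+\Xi/b)^{-1/2}\le(e/200)^{1/2}<0.12 .
$$
For some member of the family, this event therefore has probability below $0.13$. Comparison with (17) shows that the total variation error exceeds $1/2$.

For the marginal likelihood, (17) and its untruncated version show that on the family $\log Z$ is within $0.02$ of $n|\bar y|^2/2+(d/2)\log(2\pi/n)$. A successful estimate thus confines $n|\bar y|^2$ to a known interval of length $4$.

Let $\theta$ be a leading unit eigenvector of $\Xi$. The variable $V=\sqrt n\langle\theta,\bar y\rangle$ is conditionally normal with standard deviation at least $200/\sqrt2$, and is independent of the other principal components. Given those components, success confines $V^2$ to an interval of length $4$, and hence $V$ to a set of Lebesgue measure at most $4$. This has probability below $0.02$. So the success probability is below $3/4$ for some member of the family. ∎
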